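\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bphi}{\boldsymbol{\phi}}
\newcommand{\bpsi}{\boldsymbol{\psi}}
\newcommand{\hx}{\mathsf{x}}
\newcommand{\htt}{\mathsf{t}}
\newcommand{\hm}{\mathsf{m}}
\newcommand{\MK}{\mathfrak{M}_K}

\title[Long-time amplitude of finite-mass solutions]{The long-time amplitude of every finite-mass solution of the focusing nonlinear Schr\"odinger equation}
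\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Rogue waves of infinite order are square-integrable solutions of the focusing nonlinear Schr\"odinger equation that contain no solitons and yet decay like $t^{-1/3}$, more slowly than radiation. In this paper we determine the long-time amplitude of every solution in $L^2(\R)$, with no further assumption on its decay, smoothness, or spectrum. Once the solitons are removed, the amplitude is given by an explicit solution of the elliptic dispersionless system, built from a Newtonian potential of the spectral measure. The formula holds for the locally averaged mass density at all large times, and strongly in $L^2$ outside a set of times of density zero. It contains the Zakharov--Manakov law and the profile of the infinite-order rogue waves as its two extreme cases. Between them it gives new regimes: a spectral measure of dimension $d$ produces waves of amplitude $t^{-1/(3-d)+o(1)}$.
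\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Solutions of finite mass}
The focusing nonlinear Schr\"odinger equation
\begin{equation}
\ii q_t+\tfrac12q_{xx}+|q|^2q=0,\qquad q(\diamond,0)=q_0,
\label{nls}
\end{equation}
has a global solution for each $q_0\in L^2(\R)$. On bounded time intervals the solution depends continuously on $q_0$ in $C_tL^2_x\cap L^4_tL^\infty_x$ \cite{Tsutsumi,Cazenave}. The equation is the compatibility condition for the Lax pair \cite{ZS}
\begin{equation}
\bpsi_x=\begin{bmatrix}-\ii z&q\\-q^*&\ii z\end{bmatrix}\bpsi,\qquad
\bpsi_t=\begin{bmatrix}-\ii z^2+\frac\ii2|q|^2&zq+\frac\ii2q_x\\-zq^*+\frac\ii2q_x^*&\ii z^2-\frac\ii2|q|^2\end{bmatrix}\bpsi,
\label{lax}
\end{equation}
where $*$ denotes complex conjugation. Throughout, $y:=\Im(z)$, $\sigma_2$ and $\sigma_3$ are Pauli matrices, and $\|\diamond\|$ is the $L^2$-norm of a function or the operator norm of a matrix.

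For a potential $p\in L^2(\R)$ and $z\in\C_+$, the first equation in \eqref{lax} has Jost solutions $\bphi_\pm(x;z)\ee^{\pm\ii zx}$ with $\bphi_-(-\infty;z)=(1,0)^\top$ and $\bphi_+(+\infty;z)=(0,1)^\top$. The zeros $z_j\in\C_+$ of their Wronskian $a(z;p):=\det[\bphi_-,\bphi_+]$, listed with multiplicity, are the \emph{eigenvalues} of $p$. The following trace formula is known \cite{KT18}; a short proof is included in Section~\ref{s:jost}.

\begin{proposition}
There is a unique finite positive measure $\mu$ on $\R$ such that
\begin{equation}
-\ln|a(z;p)|=P_\mu(z)+\sum_j\ln\left|\frac{z-z_j^*}{z-z_j}\right|,\qquad P_\mu(z):=\frac12\int_\R\frac{y\dd\mu(s)}{|z-s|^2}.
\label{factor}
\end{equation}
Writing $|\mu|:=\mu(\R)$, one has
\begin{equation}
\|p\|^2=|\mu|+4\sum_j\Im(z_j).
\label{trace}
\end{equation}
The function $a(z;q(\diamond,t))$ is independent of $t$.
\label{p:trace}
\end{proposition}

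We call $\mu$ the \emph{spectral measure}. We call $p$ a \emph{pure soliton state} if $\mu=0$. The pure soliton states with finitely many eigenvalues are the multisolitons \cite{KT20}.

\subsection{Dependence on the spectrum}
For generic data with $xq_0,q_0'\in L^2(\R)$, there are finitely many eigenvalues and $\mu$ has a continuous density $\mu'$. The solution then resolves into solitons and radiation \cite{BJM}, and the radiation obeys the law of Zakharov and Manakov \cite{ZM}:
\begin{equation}
|q(x,t)|^2\approx\frac1{2t}\mu'\left(-\frac x{2t}\right).
\label{ZM}
\end{equation}

This description does not extend to $L^2(\R)$. The general rogue waves of infinite order $\Psi$ have mass $\|\Psi\|^2=8$, and in the region $|x|<54^{1/3}t^{2/3}$ they satisfy
\begin{equation}
|\Psi(x,t)|\approx\tfrac13t^{-1/3}\sqrt{54^{2/3}-x^2t^{-4/3}};
\label{rogue}
\end{equation}
see \cite{BLM} and \cite[Theorems 1.9 and 1.22]{BM24}. Bilman and Miller \cite{BM25} described how this mass persists in a parametric limit in which $\Psi$ tends to zero locally uniformly. Very recently, Bilman, Laurens, and Miller \cite{BLaM} proved that $a(z;\Psi)=\ee^{-4\ii/z}$. Thus $\Psi$ has no eigenvalues and $\mu=8\delta_0$. They ask whether slow temporal decay can be characterized by spectral data.

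Behind this question lies a more general one: what takes the place of \eqref{ZM} and \eqref{rogue} for an arbitrary solution of finite mass? Unweighted data for the defocusing equation are studied in \cite{Chen}, and soliton resolution for a large class of data for the Benjamin--Ono equation is proved in \cite{GGM}. Both problems have selfadjoint Lax operators. For \eqref{nls} the Lax operator is not selfadjoint, there may be infinitely many eigenvalues, and $\mu$ may have atoms and a singular continuous part.

\subsection{Main results}
We show that a single formula covers all cases. For $\lambda=u+\ii v\in\C_+$, define the \emph{hodograph map} of $\mu$ by
\begin{equation}
\hx(\lambda):=\frac14\int_\R\frac{s-3u}{|s-\lambda|^3}\dd\mu(s),\qquad
\htt(\lambda):=\frac14\int_\R\frac{\dd\mu(s)}{|s-\lambda|^3}.
\label{hodo}
\end{equation}

\begin{proposition}
If $\mu\neq0$, then $(\hx,\htt)$ is a diffeomorphism of $\C_+$ onto an open subset $\Omega$ of the half-plane $t>0$. Denote its inverse by $\lambda(x,t)=u(x,t)+\ii v(x,t)$, and set $v:=0$ outside $\Omega$. Then $\lambda_t=(2u+\ii v)\lambda_x$ in $\Omega$, and for all $t>0$,
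\begin{equation}
\int_\R v(x,t)^2\dd x=|\mu|,\qquad 4tv(x,t)^3\le|\mu|.
\label{vmass}
\end{equation}
\label{p:hodo}
\end{proposition}

The equation for $\lambda$ is the dispersionless form of \eqref{nls}, with density $v^2$ and velocity $-2u$. If $\mu=0$ we put $v\equiv0$. Our main result is the following.

\begin{theorem}[Asymptotic behavior of $|q(x,t)|$ for arbitrary data in $L^2$]
Let $q_0\in L^2(\R)$ have eigenvalues $\{z_j\}$ and spectral measure $\mu$. For each $t>0$ there is a finite sum $Q(\diamond,t)=\sum_kQ_k(\diamond,t)$ of pure soliton states, whose eigenvalues form disjoint sublists of $\{z_j\}$, such that as $t\to+\infty$
\begin{equation}
\sum_k\|Q_k(\diamond,t)\|^2\to4\sum_j\Im(z_j),\qquad\sum_{k\ne l}\int_\R|Q_kQ_l|\dd x\to0,
\label{Qprops}
\end{equation}
and the following hold.
\begin{enumerate}
\item[(i)] There are partitions of $\R$ into finitely many intervals, depending on $t$, such that if $\mathbb E_t$ replaces a function by its average on each interval (by zero on the unbounded ones), then
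\begin{equation}
\lim_{t\to+\infty}\int_\R\left|\mathbb E_t\left[|q-Q|^2\right]-v^2\right|\dd x=0.
\label{weak}
\end{equation}
\item[(ii)] There is a set $\mathcal T\subset(0,+\infty)$ with $|\mathcal T\cap(0,T)|/T\to1$ as $T\to+\infty$, such that
\begin{equation}
\lim_{\mathcal T\ni t\to+\infty}\big\|\,|q(\diamond,t)-Q(\diamond,t)|-v(\diamond,t)\big\|=0.
\label{strong}
\end{equation}
\end{enumerate}
In particular, $Q=0$ if there are no eigenvalues.
\label{t:main}
\end{theorem}

The proof is completed in Section~\ref{s:proofmain}. We do not know whether the exceptional times in (ii) can be removed.

For a constant density $\mu'$, \eqref{hodo} gives $x=-2ut$ and $v^2=\mu'/(2t)$, which is \eqref{ZM}. For $\mu=8\delta_0$ it gives $x=-3ut$ and $|\lambda|^3=2/t$, which is \eqref{rogue}. No continuity or self-similarity of $\mu$ is needed in general, and the theorem accounts for all of the mass in \eqref{trace}.

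Our next result describes the phase. Let $\mu'(s)$ be the symmetric derivative of $\mu$. It exists in $(0,+\infty]$ for $\mu$-a.e.\ $s$, and it is infinite precisely on the singular part of $\mu$.

\begin{theorem}[Local structure of $q(x,t)$]
Let $\mu\neq0$ and $L>0$. For $(x,t)\in\Omega$, with $u+\ii v=\lambda(x,t)$, set
\begin{equation*}
D(x,t):=\min\left\{1,\ \min_{|c|=1}\int_{-L}^L\left|\frac{\ee^{2\ii u\xi/v}}v\,q\left(x+\frac\xi v,t\right)-c\,\ee^{\ii\xi^2/(2tv^2)}\right|\dd\xi\right\}.
\end{equation*}
Then
\begin{equation}
\lim_{T\to+\infty}\frac1T\int_0^T\!\!\int_\R D(x,t)\,v(x,t)^2\dd x\dd t=0.
\label{local}
\end{equation}
Moreover, as $t\to+\infty$, the distribution of $2tv^2$ under $v^2\dd x$ converges weakly on $[0,+\infty]$ to the distribution of $\mu'$ under $\mu$.
\label{t:local}
\end{theorem}

The proof is given in Section~\ref{s:prooflocal}. The absolutely continuous part of $\mu$ thus produces the familiar dispersive chirp, while the singular part produces waves that are locally \emph{plane waves}. This is perhaps surprising. A plane wave of amplitude $v$ is modulationally unstable on the time scale $v^{-2}$, and here $v^{-2}=o(t)$. Nevertheless, for all initial data, the instability affects only a vanishing fraction of the mass on average.

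We can now answer the question of \cite{BLaM}. Let $\mu_{\rm ac}$ and $\mu_{\rm pp}$ denote the absolutely continuous and atomic parts of $\mu$, and let $B(s,r)$ be the open disk of radius $r$ centered at $s$.

\begin{corollary}[Decay rates and spectral type]
Suppose that $q_0\ne0$ has no eigenvalues.
\begin{enumerate}
\item[(i)] Let first $t\to+\infty$ in $\mathcal T$ (taking upper or lower limits), and then $L\to+\infty$. The mass of $q(\diamond,t)$ in $\{|q|\ge t^{-1/3}/L\}$ tends to $|\mu_{\rm pp}|$, and its mass in $\{|q|\le Lt^{-1/2}\}$ tends to $|\mu_{\rm ac}|$.
\item[(ii)] Suppose that $\ln\mu(B(s,r))/\ln r\to d$ as $r\downarrow0$ for $\mu$-a.e.\ $s$, and let $\epsilon>0$. Then the mass of $q(\diamond,t)$ outside the set where
\begin{equation*}
t^{-\frac1{3-d}-\epsilon}\le|q(x,t)|\le t^{-\frac1{3-d}+\epsilon}
\end{equation*}
tends to zero as $t\to+\infty$ in $\mathcal T$. Also $\|q(\diamond,t)\|_{L^\infty}\ge t^{-\frac1{3-d}-\epsilon}$ for all large $t$.
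\end{enumerate}
\label{c:rates}
\end{corollary}

The proof is given in Section~\ref{s:proofrates}. Every exponent between $\frac13$ and $\frac12$ occurs for smooth solutions, as one sees by applying the following result to Cantor measures.

\begin{proposition}
Every finite positive singular measure $\mu$ is the spectral measure of some $p\in L^2(\R)$ without eigenvalues. If $\mu$ has compact support, one can take $p\in\bigcap_kH^k(\R)$.
\label{p:exist}
\end{proposition}

This is proved in Appendix~\ref{a:exist}.

The theorems are proved by magnifying the $z$-plane about a $\mu$-typical point. Near a singular point, the logarithms of the sizes of three solutions of the Lax pair converge, after normalization, to subharmonic functions. A maximum principle identifies these limits, and it takes the place of a steepest-descent analysis. Their $x$-dependence bounds the local mass from below. Their $t$-dependence, which is the growth rate of modulational instability, bounds the local average of $|q|$ from below. By \eqref{trace} there is no mass to spare, so both bounds are asymptotic equalities.

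Several ingredients have earlier sources. The hodograph method is classical for this system \cite{GS}; an electrostatic form of it, with the $t^{2/3}$ solution as a monopole, appears in \cite{BGU}. The level sets of $\htt$ resemble those in Biane's description of free convolution \cite{Biane}. The function $h$ of Section~\ref{s:h} is the phase associated with a genus-zero $g$-function in the sense of \cite{DVZ}. Subharmonic limits whose maximum is attained more than once were used in value distribution theory by Eremenko and Sodin \cite{ES}. The entire matrix $\F$ below is that of the robust inverse scattering transform \cite{BM19}, and $\F^{-1}\F_z$ is Sym's formula \cite{Sym}. The parabolic cylinder model of Section~\ref{s:ac} goes back to Its \cite{Its}.

\section{The Lax pair and the hodograph map}
\subsection{Jost solutions and proof of Proposition~\ref{p:trace}}
\label{s:jost}
The components of $\bphi_-=(\phi_1,\phi_2)^\top$ are determined by
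\begin{equation*}
\phi_1(x)=1+\int_{-\infty}^xp\phi_2\dd x',\qquad\phi_2(x)=-\int_{-\infty}^x\ee^{2\ii z(x-x')}p^*\phi_1\dd x'.
\end{equation*}
On a half-line $(-\infty,x_0)$, Young's inequality gives $\|\phi_2\|\le\|p\|\sup|\phi_1|/(2y)$. So the system is solved by contraction when $x_0$ is sufficiently negative, and the solution extends to $\R$ by the differential equation. It is nonzero, analytic in $z\in\C_+$, and continuous in $p\in L^2(\R)$. Since $\partial_x|\bphi_-|^2=-4y|\phi_2|^2$, we have $|\bphi_-|\le1$. The same applies to $\bphi_+$. Hence $a=\phi_1(+\infty)$ satisfies
\begin{equation}
|a|\le1,\qquad|a-1|\le\|p\|^2/(2y).
\label{abound}
\end{equation}
For $z=\ii y$ and $y\to+\infty$, we have $\phi_1\to1$ uniformly and $2y\phi_2\to-p^*$ in $L^2$. Therefore
\begin{equation}
-2y\ln|\phi_1(x;\ii y)|\to\int_{-\infty}^x|p|^2\dd x',\qquad x\in\R\cup\{+\infty\}.
\label{largey}
\end{equation}
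Insert the canonical factorization of the bounded analytic function $a$ into \eqref{largey} with $x=+\infty$. Fatou's lemma excludes a factor $\ee^{\ii cz}$ and shows that the right-hand side of \eqref{trace} is finite. Dominated convergence then gives \eqref{trace}. The conservation of $a$ is classical for Schwartz data and extends by continuity. This proves Proposition~\ref{p:trace}.

The Green function $G(z,z'):=\ln|(z-z'^*)/(z-z')|$ satisfies $\int_\R G(s+\ii y,z')\dd s\le2\pi\Im(z')$. Consequently
\begin{equation}
-\int_\R\ln|a(s+\ii y;p)|\dd s\le\frac\pi2\|p\|^2,\qquad y>0.
\label{line}
\end{equation}

\begin{lemma}
For each $x$, the functions $-\ln|\bphi_\pm(x;z)|$ are Green potentials $\int G(z,z')\dd\rho(z')$ of positive measures on $\C_+$ with $\int\Im(z')\dd\rho(z')<\infty$.
\label{l:green}
\end{lemma}
\begin{proof}
The function $U_x:=-\ln|\bphi_-(x;\diamond)|$ is nonnegative and superharmonic, and it is at most $-\ln|\phi_1|$. By the Riesz decomposition, \eqref{largey}, and Fatou's lemma,
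\begin{equation*}
U_x=P_{\mu_x}+\int G(\diamond,z')\dd\rho_x(z'),\qquad|\mu_x|+4\int\Im(z')\dd\rho_x\le\int_{-\infty}^x|p|^2\dd x'.
\end{equation*}
Since $|U_x-U_{x'}|\le2y|x-x'|$, the greatest harmonic minorants $P_{\mu_x}$ and $P_{\mu_{x'}}$ obey the same bound. Thus $\mu_x$ is independent of $x$, and letting $x\to-\infty$ gives $\mu_x=0$. The argument for $\bphi_+$ is symmetric.
\end{proof}

If $y\ge\|p\|^2$, then $|\phi_1-1|\le\frac12$, and $r:=\phi_2/\phi_1$ solves
\begin{equation}
r_x=2\ii zr-p^*-pr^2,\qquad|r|\le2,\quad\|r\|\le\|p\|/y.
\label{riccati}
\end{equation}
This is the only solution of the differential equation in $H^1(\R)$, because any such solution yields the Jost function $\exp(\int_{-\infty}^xpr)(1,r)^\top$. By compactness it follows that
\begin{equation}
p_n\rightharpoonup p\ \text{in }L^2,\quad y\ge\sup_n\|p_n\|^2\quad\Longrightarrow\quad r_n\to r\ \text{locally uniformly in }x.
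\label{weakcont}
\end{equation}

\subsection{The fundamental matrix}
From now on we fix a solution $q$. Let $\theta:=xz+tz^2$ and $\bpsi_\pm(x,t;z):=\bphi_\pm\ee^{\pm\ii\theta}$, where $\bphi_\pm$ belong to the potential $q(\diamond,t)$. Put $\be_\pm(z):=\bpsi_\pm(0,0;z)$. With $\bpsi_-=(\psi_1,\psi_2)^\top$, define
\begin{equation*}
\varsigma:=\frac{|\psi_1|^2-|\psi_2|^2}{|\bpsi_-|^2},\qquad\omega:=-\frac{2\ii\psi_1\psi_2^*}{|\bpsi_-|^2},\qquad\text{so that}\quad\varsigma^2+|\omega|^2=1.
\end{equation*}
The first equation in \eqref{lax} gives
\begin{equation}
\partial_x\ln|\bpsi_-|=y\varsigma,\qquad\omega_x=-2\ii\Re(z)\omega+2\varsigma(\ii q-y\omega).
\label{spin}
\end{equation}

\begin{lemma}
There is a matrix solution $\F(x,t;z)$ of the first equation in \eqref{lax}, entire in $z$, with $\det\F=1$, $\F(z^*)=\sigma_2\F(z)^*\sigma_2$, and $\bpsi_\pm=\F\be_\pm$ for $z\in\C_+$. Along any $C^1$ curve $x=X(t)$,
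\begin{align}
\ln|\bpsi_-|\Big|_{t_1}^{t_2}&=y\int_{t_1}^{t_2}\left[(X'+2\Re(z))\varsigma+\Re(q\omega^*)\right]\dd t,&&z\in\C_+,\label{growth}\\
\left\|\F^{-1}\F_z\Big|_{t_1}^{t_2}\right\|&\le\int_{t_1}^{t_2}\left(|X'+2z|+|q|\right)\dd t,&&z\in\R.\label{sym}
\end{align}
\label{l:F}
\end{lemma}
\begin{proof}
For Schwartz data, $\bpsi_\pm$ solve both equations \eqref{lax}. Let $\F$ be the simultaneous solution with $\F(0,0;z)=\mathbb I$. Then \eqref{growth} follows by computing $\Re(\bpsi_-^\dagger\dd\bpsi_-)$. To get \eqref{sym}, differentiate \eqref{lax} in $z$ and use that $\F$ is unitary for real $z$. Cramer's rule gives
\begin{equation}
a\,\F\mathbf c=\det[\mathbf c,\be_+]\,\bpsi_--\det[\mathbf c,\be_-]\,\bpsi_+,\qquad\mathbf c\in\C^2,
\label{cramer}
\end{equation}
and so
\begin{equation}
0\le\ln\|\F\|\le|\Im(\theta)|+\ln2-\ln|a|,\qquad z\in\C_+.
\label{Fbound}
\end{equation}
The function $\ln\|\F\|$ is subharmonic in $\C$ and symmetric about $\R$. By \eqref{line} and the mean value inequality, it is bounded on compact sets in terms of $\|q_0\|$ alone. Now approximate $q_0$ by Schwartz functions. The matrices $\F$ converge on $\C_+\setminus\{z_j\}$ by \eqref{cramer}, and hence on $\C$ by Vitali's theorem. All the assertions, including \eqref{cramer} and \eqref{Fbound}, pass to the limit because the solutions converge in $C_tL^2_x\cap L^4_tC_0(\R)$.
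\end{proof}

Define
\begin{gather*}
\ell_1:=\ln|\bpsi_-|,\qquad\ell_2:=\ln|\bpsi_+|,\qquad\ell_3:=\ln\|a\F\|,\\
E(z):=-\ln|\be_-(z)|-\ln|\be_+(z)|+\sum_jG(z,z_j).
\end{gather*}
Each $\ell_j$ is subharmonic in $z\in\C_+$, and for $\{j,k,l\}=\{1,2,3\}$,
\begin{equation}
\begin{gathered}
\ell_1\le\Im(\theta),\qquad\ell_2\le-\Im(\theta),\\
\ell_j\le\max\{\ell_k,\ell_l\}+\ln2+E,\qquad\ell_j+\ell_k\ge-P_\mu-E.
\end{gathered}
\label{three}
\end{equation}
The third inequality holds because the three linear maps of $\mathbf c$ in \eqref{cramer} have norms $\ee^{\ell_3}$, $|\be_+|\ee^{\ell_1}$, and $|\be_-|\ee^{\ell_2}$. The fourth follows from $|a|\le|\bpsi_-||\bpsi_+|$ and $|\be_\pm|\le\|\F\||\bpsi_\pm|$. By Lemma~\ref{l:green}, $E$ is the Green potential of a measure $\rho$ for which $\dd\kappa:=\Im(z')\dd\rho$ is a finite measure on the \emph{open} half-plane.

\subsection{Proof of Proposition~\ref{p:hodo}}
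Assume until Section~\ref{s:global} that $\mu\ne0$. Let $\langle\sigma\rangle:=\sqrt{1+\sigma^2}$, and introduce the \emph{mass coordinate}
\begin{equation*}
\hm(\lambda):=\int_\R k\left(\frac{s-u}v\right)\dd\mu(s),\qquad k(\sigma):=\frac34\int_\sigma^{+\infty}\langle\sigma'\rangle^{-5}\dd\sigma',
\end{equation*}
noting that $k(-\infty)=1$. In terms of $c_j:=\int(s-u)^j|s-\lambda|^{-5}\dd\mu(s)$ we have $\htt_u=\frac34c_1$, $\htt_v=-\frac34vc_0<0$, and $c_2+v^2c_0=4\htt$. Differentiating $\hx$ and $\hm$ in the same way gives
\begin{equation}
\dd\hx+2u\dd\htt=v(\htt_v\dd u-\htt_u\dd v)=-v^{-2}\dd\hm.
\label{forms}
\end{equation}
Hence $\dd\hx+(2u+\ii v)\dd\htt=v(\htt_v+\ii\htt_u)\dd\lambda$. This shows that the hodograph map is a local diffeomorphism whose local inverses satisfy $\lambda_t=(2u+\ii v)\lambda_x$.

The level set $\htt=t$ is a graph $v=V_t(u)$ over the open set $O_t:=\{u:\int|s-u|^{-3}\dd\mu(s)>4t\}$, and clearly $4tV_t^3\le|\mu|$. Along this graph, the Cauchy--Schwarz inequality $c_1^2\le c_0c_2$ gives
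\begin{equation}
0<\frac{\dd\hm}{\dd u}=-v^2\frac{\dd\hx}{\dd u}=\frac34v^2\left(v^2c_0+\frac{c_1^2}{c_0}\right)\le3tv^2.
\label{dmdu}
\end{equation}
So $\hx$ decreases strictly on each component of $O_t$. For the measure $\mu+\epsilon\ee^{-s^2}\dd s$ one has $O_t=\R$, and letting $\epsilon\downarrow0$ shows that $\hx$ is nonincreasing on all of $O_t$. It is therefore strictly decreasing, and the hodograph map is injective.

At a finite endpoint of a component $(u_-,u_+)$ of $O_t$, $V_t$ tends to zero and $\mu$ has no atom. By dominated convergence, $\hm$ increases along the component from $\mu((-\infty,u_-])$ to $\mu((-\infty,u_+))$. Also $\mu(\R\setminus O_t)=0$, because $\mu'>0$ holds $\mu$-a.e. Thus $\hm$ maps the level set injectively onto a subset of full measure in $(0,|\mu|)$. As $|\dd\hm|=v^2|\dd\hx|$ on the level set, \eqref{vmass} follows. \qed

\medskip
We write $\lambda[m,t]$ for the point with $(\hm,\htt)=(m,t)$, and we set $X(m,t):=\hx(\lambda[m,t])$. For each $t$ these are defined for a.e.\ $m$. By \eqref{forms}, $X_t=-2u$ and $X_m=-v^{-2}$. We also use the quantile function $s(m):=\inf\{s:\mu((-\infty,s])\ge m\}$, which carries Lebesgue measure on $(0,|\mu|)$ to $\mu$.

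\subsection{Regular points}
For $\lambda\in\C_+$ define the magnified measure
\begin{equation*}
\nu_\lambda(A):=\frac{\mu(u+vA)}{\htt(\lambda)v^3},\qquad A\subset\R.
\end{equation*}
Let $\MK$ be the set of positive measures $\nu$ on $\R$ such that
\begin{equation*}
\int_\R\langle\sigma\rangle^{-3}\dd\nu=4,\qquad\nu((-r,r))\le Kr^{3/2}\quad\text{for all }r\ge1.
\end{equation*}
This set is compact in the vague topology. The integral of any continuous function that is $O(\langle\sigma\rangle^{-2})$ depends continuously on $\nu\in\MK$. In particular $P_\nu$ and the hodograph map $(\hx_\nu,\htt_\nu)$ are defined and depend continuously on $\nu$, together with their derivatives. There is also a radius $r_K$ such that $\nu((-r_K,r_K))\ge2$ for all $\nu\in\MK$.

We call $\lambda$ \emph{$K$-regular} if $\nu_\lambda\in\MK$. The first of the two conditions holds automatically.

\begin{lemma}
For every $t>0$, the set of $m$ for which $\lambda[m,t]$ is not $K$-regular has measure at most $C|\mu|/K$, where $C$ is an absolute constant. If $\lambda[m,t]=u+\ii v$ is $K$-regular, then $|u-s(m)|\le C_Kv$.
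\label{l:regular}
\end{lemma}
\begin{proof}
For $u\in O_t$ we have $t=\int_{V_t}^\infty|\htt_v|\dd v$, and hence $2t^2V_t^2\le\int_{V_t}^\infty v^3\htt_v^2\dd v$. By \eqref{forms}, the injective map $(\hm,\htt)$ has Jacobian of modulus $v^3|\nabla\htt|^2$. Integrating in $u$ gives
\begin{equation}
\int_{O_t}V_t^2\dd u\le\frac1{2t^2}\iint_{\htt<t}v^3|\nabla\htt|^2\dd u\dd v=\frac{|\mu|}{2t}.
\label{weaktype}
\end{equation}
If $\lambda=u+\ii V_t(u)$ is not $K$-regular, then $\nu_\lambda((-2^j,2^j))>K2^{3(j-1)/2}$ for some $j\ge1$. This implies $\htt(u+\ii2^jV_t(u))\ge\tau_j:=Kt2^{-5-3j/2}$, so that $u\in O_{\tau_j}$ and $V_t(u)\le2^{-j}V_{\tau_j}(u)$. By \eqref{dmdu} and \eqref{weaktype}, the corresponding values of $m$ have measure at most
\begin{equation*}
\sum_{j\ge1}3t\,4^{-j}\frac{|\mu|}{2\tau_j}=\frac{48|\mu|}K\sum_{j\ge1}2^{-j/2}.
\end{equation*}

If $\lambda$ is $K$-regular and $r\ge r_K$, then
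\begin{equation*}
\frac{\mu((-\infty,u+rv])-m}{tv^3}=\int_{\sigma\le r}(1-k)\dd\nu_\lambda-\int_{\sigma>r}k\dd\nu_\lambda\ge2(1-k(-r_K))-CKr^{-5/2}.
\end{equation*}
This is positive for some $r=C_K$, and so $s(m)\le u+C_Kv$. The lower bound is symmetric.
\end{proof}

\subsection{Rescaling}
\label{s:rescale}
Call $m$ \emph{typical} if $s=s(m)$ has the following properties as $r\downarrow0$:
\begin{itemize}
\item $\mu(B(s,r))/(2r)\to\mu'(s)\in(0,+\infty]$, and if $\mu'(s)$ is finite, then $r^{-1}\mu(s+r\,\diamond)$ converges vaguely to $\mu'(s)\dd\sigma$;
\item $\kappa(B(s,r))=o(\mu(B(s,r)))$.
\end{itemize}
The measures $\kappa$ and $\mu$ are mutually singular on $\C$. So almost every $m$ is typical, by the differentiation theorems of Lebesgue and Besicovitch.

A \emph{$K$-admissible sequence} consists of a typical $m$ and times $t_n\to+\infty$ at which $\lambda_n=u_n+\ii v_n:=\lambda[m,t_n]$ is $K$-regular. Note that $v_n\to0$ by \eqref{vmass}. In proving limiting statements about such sequences we pass to subsequences freely, so we may assume that $\nu_n:=\nu_{\lambda_n}\to\nu\in\MK$. Put $x_n:=X(m,t_n)$ and $N_n:=t_nv_n^2$, and rescale by
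\begin{equation*}
z=u_n+v_n\hat z,\qquad\lambda=u_n+v_n\hat\lambda,\qquad t=t_n\hat t,\qquad x+2u_nt=t_nv_n\hat x.
\end{equation*}
In the new variables the hodograph map of $\mu$ becomes that of $\nu_n$, and
\begin{equation}
\Im(\theta)=N_n\Im(\hat x\hat z+\hat t\hat z^2),\qquad P_\mu(z)=N_nP_{\nu_n}(\hat z).
\label{scaled}
\end{equation}

By the inverse function theorem and the compactness of $\MK$, for each $\epsilon\in(0,\frac1{10})$ and all $\delta>0$ sufficiently small in terms of $K$ and $\epsilon$,
\begin{equation}
|\hat x-\hat x_n|\le2\delta,\quad|\hat t-1|\le2\delta\quad\Longrightarrow\quad(x,t)\in\Omega,\quad|\hat\lambda-\ii|\le\epsilon.
\label{square}
\end{equation}
On this square, $\hat\lambda$ converges to a local inverse of the hodograph map of $\nu$. Since $\dd\hat x/\dd\hat t=-2\hat u$ along the trajectory $x=X(m,t)$, the trajectory exists and satisfies $|\hat x-\hat x_n|\le\delta$ for $1\le\hat t\le1+\delta$.

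\begin{lemma}
Along a $K$-admissible sequence, with $s=s(m)$:
\begin{enumerate}
\item[(i)] $N_n\to\frac12\mu'(s)$, and $\dd\nu=2\dd\sigma$ if $\mu'(s)$ is finite;
\item[(ii)] $E/N_n\to0$ in $L^1$ on each half-disk $\{\hat z\in\C_+:|\hat z|<r\}$;
\item[(iii)] $0\le N_n^{-1}\ln\|\F\|\le C|\Im(\hat z)|$ for $(\hat x,\hat t,\hat z)$ in a bounded set, with $C$ independent of $n$.
\end{enumerate}
\label{l:scale}
\end{lemma}
\begin{proof}
By Lemma~\ref{l:regular}, $|u_n-s|\le C_Kv_n$. Hence $\mu(B(s,v_n))/v_n=O(N_n)$, and so $N_n\to+\infty$ if $\mu'(s)=+\infty$. Otherwise $N_n\nu_n\to\mu'(s)\dd\sigma$, and (i) follows from $\int\langle\sigma\rangle^{-3}\dd\sigma=2$.

For (ii), we use the bound on the horizontal integrals of $G$ when $|z'-s|\le2r$, and the bound $G(z,z')\le2y\Im(z')/|z-z'|^2$ otherwise. This gives
\begin{equation*}
\frac1{r^2}\iint_{B(s,r)\cap\C_+}E\le C\int\frac{r\dd\kappa(z')}{r^2+|z'-s|^2}=C\int_0^\infty\frac{2rr'\kappa(B(s,r'))}{(r^2+r'^2)^2}\dd r'.
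\end{equation*}
The last integral with $\mu$ in place of $\kappa$ equals $2P_\mu(s+\ii r)$, which is bounded away from zero as $r\downarrow0$. Since $m$ is typical, the right-hand side is $o(P_\mu(s+\ii r))$. When $r$ is a fixed multiple of $v_n$, we have $P_\mu(s+\ii r)=O(N_n)$ by \eqref{scaled}. This proves (ii).

The same estimate of the Poisson kernel gives, for all $\nu\in\MK$ and $r\ge1$,
\begin{equation}
\iint_{B(0,r)\cap\C_+}P_\nu\le CKr^{5/2}.
\label{Pmean}
\end{equation}
By \eqref{Fbound}, (ii), and the mean value inequality, $N_n^{-1}\ln\|\F\|$ is therefore locally bounded in $\hat z\in\C$, uniformly in $n$. It is subharmonic and vanishes on $\R$, so the maximum principle in a half-disk gives (iii).
\end{proof}

The next two sections prove the following local estimates.

\begin{proposition}
Let $K$ and $\epsilon\in(0,\frac1{10})$ be given, and let $\delta>0$ be sufficiently small in terms of $K$ and $\epsilon$. Along every $K$-admissible sequence, with $I_n:=[x_n,x_n+\delta t_nv_n]$,
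\begin{gather}
\int_{I_n}|q(x,t_n)|^2\dd x\ge(1-o(1))\int_{I_n}v(x,t_n)^2\dd x,\label{keyx}\\
\frac1{\delta t_nv_n}\int_{t_n}^{(1+\delta)t_n}|q(X(m,t),t)|\dd t\ge1-C\epsilon-o(1),\label{keyt}
\end{gather}
where $C$ is an absolute constant.
\label{p:key}
\end{proposition}

\section{Asymptotic behavior of $q(x,t)$ as $t\to+\infty$: the case $\mu'(s)=+\infty$}
\subsection{Construction of $h(z)$}
\label{s:h}
In this subsection and the next we omit the hats. Fix $\nu\in\MK$ and $\lambda=u+\ii v\in\C_+$. Let $(x,t):=(\hx_\nu(\lambda),\htt_\nu(\lambda))$, $P:=P_\nu$, and $H(z):=\Im(xz+tz^2)$. For $z\in\C_+$ define
\begin{equation*}
R(z):=\sqrt{(z-u)^2+v^2},\qquad\Gamma(z):=\frac14\int_\R\frac{\dd\nu(s)}{|s-\lambda|^3(z-s)},\qquad h(z):=R(z)^3\Gamma(z).
\end{equation*}
We take the principal square root. Its cut is the vertical ray above $\lambda$, and $R(s)=|s-\lambda|$ for $s\in\R$. For fixed $z$ and varying $\lambda$,
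\begin{equation}
\dd h=R\dd\hx_\nu+(z+u)R\dd\htt_\nu.
\label{dh}
\end{equation}
By linearity it suffices to check this for a point mass at $s$. Then $\hx=(s-3u)\htt$, $h=\htt R^3/(z-s)$, and $R^2=|s-\lambda|^2+(z-s)(z+s-2u)$. Using $\frac32\htt\dd|s-\lambda|^2=-|s-\lambda|^2\dd\htt$, both sides of \eqref{dh} are found to equal $R[(z+s-2u)\dd\htt-3\htt\dd u]$.

Since $-\pi<\arg\Gamma<0$, the function $\zeta(z):=R(z)^2\Gamma(z)^{2/3}$ is analytic in $\C_+$, and it vanishes only at $z=\lambda$. Off the cut we have $h=\zeta^{3/2}$ with the determination
\begin{equation}
\arg\zeta=\arg(R^2)+\tfrac23\arg\Gamma\in\left(-\tfrac53\pi,\pi\right),
\label{argzeta}
\end{equation}
where $\arg(R^2)\in(-\pi,\pi)$ has the sign of $\Re(z)-u$. Divide the $\zeta$-plane into three sectors
\begin{equation*}
S_1:\ -\tfrac43\pi<\arg\zeta<-\tfrac23\pi,\qquad S_2:\ 0<\arg\zeta<\tfrac23\pi,\qquad S_3:\ -\tfrac23\pi<\arg\zeta<0,
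\end{equation*}
understood modulo $2\pi$, and define continuous functions on $\C_+$ by
\begin{equation*}
A_j(z):=\begin{cases}-|\Im(h(z))|,&\zeta(z)\in S_j,\\ \phantom{-}|\Im(h(z))|,&\zeta(z)\notin S_j,\end{cases}\qquad W_j:=A_j-\tfrac12P.
\end{equation*}
The function $W_j$ is harmonic except where $\zeta(z)$ lies on the closed ray separating the other two sectors. By \eqref{argzeta}, $\Im(h)<0$ wherever $\zeta\in S_3$.

\begin{lemma}
Near each point of $\R$, the functions $W_1$, $W_2$, and $W_3+P$ are bounded below by $-Cy$. For large $|z|$, the functions $W_1-H$, $W_2+H$, and $W_3-|H|$ are bounded below by $-C(1+P)$.
\label{l:W}
\end{lemma}
\begin{proof}
We have
\begin{equation*}
\Im(h(z))+\tfrac12P(z)=\frac14\int_\R\Im\left(\frac{R(z)^3-R(s)^3}{z-s}\right)\frac{\dd\nu(s)}{R(s)^3}.
\end{equation*}
For $z$ near a given real point, the divided difference is analytic, is real for real $z$, and has $z$-derivative $O(\langle s\rangle)$. Hence $\Im(h)=-\frac12P+O(y)$. There we also have $-\pi<\arg\zeta<\frac13\pi$, so $\Im(h)>0$ wherever $\zeta\in S_1\cup S_2$. Thus $A_1,A_2\ge-\Im(h)$ and $A_3\ge\Im(h)$, which proves the first assertion.

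For the second, translate $z$, $\lambda$, and $\nu$ so that $u=0$; this leaves $H$ unchanged. Let $\tilde h:=\operatorname{sgn}(\Re(z))\,h$. For large $|z|$ we have $\tilde h=(z^3+\frac32v^2z+e(z))\Gamma(z)$, where $e$ is analytic and bounded near $\infty$ and is real on $\R$. Since $y|\Gamma|\le t$ and $\Im(\Gamma)=O(P)$, we get $\Im(e\Gamma)=O(1+P)$. Also,
\begin{equation*}
\Im\left(\frac{z^3+\frac32v^2z}{z-s}\right)=\Im(z^2+sz)-\frac{(s^3+\frac32v^2s)y}{|z-s|^2}.
\end{equation*}
Integrating against $\frac14|s-\lambda|^{-3}\dd\nu(s)$ and recalling \eqref{hodo}, we obtain
\begin{equation}
\Im(\tilde h)=H+O(1+P).
\label{hinf}
\end{equation}
If $\zeta\in S_1$, then by \eqref{argzeta} there are two possibilities: $-\frac43\pi<\arg\zeta<-\frac23\pi$ and $\Re(z)<0$, or $\frac23\pi<\arg\zeta<\pi$ and $\Re(z)>0$. In both cases $\Im(\tilde h)<0$. Therefore $A_1\ge\Im(\tilde h)$ everywhere. Likewise $\Im(\tilde h)>0$ if $\zeta\in S_2$, so $A_2\ge-\Im(\tilde h)$. This gives the bounds for $W_1$ and $W_2$.

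The bound for $W_3$ follows at once from \eqref{hinf} if $\zeta\notin S_3$. If $z\to\infty$ with $\Re(z)$ bounded, then $\Gamma\sim t/z$ and $\arg\zeta\to\frac23\pi$ modulo $2\pi$. So for large $z$, $\zeta\in S_3$ implies $2t|\Re(z)|\ge|x|$. In that case $\operatorname{sgn}(\Re(z))H=|H|$, and $A_3=\Im(h)=|H|+O(1+P)$.
\end{proof}

\subsection{A maximum principle}
\begin{proposition}
Let $w_1,w_2,w_3$ be subharmonic in $\C_+$. Suppose that $w_1\le H$, $w_2\le-H$, and $\limsup_{z\to s}(w_3+P)\le0$ for each $s\in\R$. Suppose also that for $\{j,k,l\}=\{1,2,3\}$,
\begin{equation}
w_j\le\max\{w_k,w_l\},\qquad w_j+w_k\ge-P.
\label{tropical}
\end{equation}
Then $w_j=W_j$ for $j=1,2,3$.
\label{p:max}
\end{proposition}
\begin{proof}
We claim that $\Delta:=\max_j(w_j-W_j)$ is subharmonic in $\C_+$. This is clear where $\zeta$ lies in one of the open sectors. Near a point where $\zeta\neq0$ lies on the ray between $S_k$ and $S_l$, the functions $W_k$ and $W_l$ are harmonic and $W_j\ge\max\{W_k,W_l\}$. By \eqref{tropical}, $\Delta=\max\{w_k-W_k,w_l-W_l\}$ there, which is subharmonic. Finally, $\Delta$ is bounded above near $z=\lambda$, so this point is removable.

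By Lemma~\ref{l:W}, $\limsup\Delta\le0$ at every real point. So $\max\{\Delta,0\}$, extended by zero, is subharmonic in $\C$. Since $w_3\le\max\{w_1,w_2\}\le|H|$, the same lemma gives $\Delta\le C(1+P)$ for large $|z|$. The mean value inequality and \eqref{Pmean} improve this to $\Delta\le C|z|^{1/2}$. The Phragm\'en--Lindel\"of principle now yields $\Delta\le0$, that is, $w_j\le W_j$ for all $j$.

If $\zeta(z)\in\overline{S_j}$, then $W_j(z)+W_k(z)=-P(z)$ for both indices $k\ne j$. The second inequality in \eqref{tropical} then forces equality in all three bounds at $z$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:key} for $\mu'(s)=+\infty$}
We restore the hats. In this case $N_n\to+\infty$. Take points $(\hat x,\hat t)$ in the square \eqref{square} that converge as $n\to\infty$. By \eqref{three}, \eqref{scaled}, and Lemma~\ref{l:scale}, the subharmonic functions $\ell_j/N_n$ of $\hat z$ are locally bounded above and bounded in $L^1_{\rm loc}(\C_+)$. They are therefore precompact in $L^1_{\rm loc}(\C_+)$. Their limits satisfy the inequalities required in Proposition~\ref{p:max} almost everywhere, and hence everywhere by averaging over small disks. Along a subsequence, then,
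\begin{equation}
\ell_j/N_n\to W_j\quad\text{and}\quad E/N_n\to0\qquad\text{for a.e. }\hat z\in\C_+.
\label{conv}
\end{equation}

\subsubsection{The estimate in time}
At $\hat\lambda=\ii$ and $\hat z=\ii\epsilon$ we have $R^2>0$, so $\zeta\in S_3$. By the compactness of $\MK$, this remains true for $(\hat\lambda,\hat z)$ in a neighborhood depending only on $K$ and $\epsilon$. We take $\delta$ so small that $\hat\lambda$ stays in this neighborhood on the square. Then $W_1=-\Im(h)-\frac12P$. Along the limiting trajectory $\dd\hat x=-2\hat u\dd\hat t$, so \eqref{dh} gives
\begin{equation*}
\frac{\dd W_1}{\dd\hat t}=-\Im\left((\hat z-\hat u)\sqrt{(\hat z-\hat u)^2+\hat v^2}\right)=-\Im(\hat z)(1+O(\epsilon)).
\end{equation*}
Fix $\hat z$ close to $\ii\epsilon$ such that \eqref{conv} holds at both ends $\hat t=1$ and $\hat t=1+\delta$ of the trajectory. We apply \eqref{growth}, in which $X_t+2\Re(z)=O(\epsilon v_n)$, and divide by $\delta N_n\Im(\hat z)$. The result is
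\begin{equation}
\frac1{\delta t_nv_n}\int_{t_n}^{(1+\delta)t_n}\Re(q\omega^*)(X(m,t),t)\dd t=-1+O(\epsilon)+o(1).
\label{align}
\end{equation}
Since $|\omega|\le1$, this proves \eqref{keyt}.

\subsubsection{The estimate in space}
Let $\F_1$ and $\F_2$ be the values of $\F$ at time $t_n$ at the left and right endpoints of $I_n$. Let $\hat I$ be the limit of the rescaled intervals. By \eqref{dh}, each $W_j$ changes across $\hat I$ by at most $\int_{\hat I}|\Im(R)|\dd\hat x$. We claim that
\begin{equation}
\limsup_{n\to\infty}N_n^{-1}\ln\|\F_2\F_1^{-1}\|\le\int_{\hat I}|\Im(R)|\dd\hat x
\label{transfer}
\end{equation}
at every $\hat z$ where \eqref{conv} holds for both endpoints. Indeed, for any basis $\mathbf c,\mathbf c'$ of $\C^2$,
\begin{equation*}
\|\F_2\F_1^{-1}\|\le\frac{|\F_1\mathbf c||\F_1\mathbf c'|}{|\det[\mathbf c,\mathbf c']|}\left(\frac{|\F_2\mathbf c|}{|\F_1\mathbf c|}+\frac{|\F_2\mathbf c'|}{|\F_1\mathbf c'|}\right).
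\end{equation*}
If $W_1+W_2=-P$ at the left endpoint, take $\mathbf c=\be_-$ and $\mathbf c'=\be_+$. The prefactor is then $\ee^{o(N_n)}$, and the two ratios are governed by $W_1$ and $W_2$. Otherwise $W_1+W_3=-P$ there, which means that $|\F_1\be_-|\|\F_1\|=\ee^{o(N_n)}$. Take $\mathbf c=\be_-$ and let $\mathbf c'$ be a unit vector orthogonal to it. The prefactor is again $\ee^{o(N_n)}$. Also $|\F_1\mathbf c'|\ge|\be_-|/|\F_1\be_-|=\ee^{o(N_n)}\|\F_1\|$, so the ratios are bounded in terms of $W_1$ and $W_3$. This proves \eqref{transfer}.

The potential $q(\diamond,t_n)\mathbf 1_{I_n}$ has $a=\ee^{\ii z|I_n|}(\F_2\F_1^{-1})_{11}$. Apply \eqref{line} to it on a line $\Im(\hat z)=\hat y\in(2,3)$ on which \eqref{transfer} holds almost everywhere. By Fatou's lemma,
\begin{equation*}
\liminf_{n\to\infty}\frac\pi{2v_nN_n}\int_{I_n}|q|^2\dd x\ge\int_{\hat I}\int_\R\left(\hat y-|\Im(R(\sigma+\ii\hat y))|\right)\dd\sigma\dd\hat x=\frac\pi2\int_{\hat I}\hat v^2\dd\hat x.
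\end{equation*}
The inner integral is evaluated using the branch of $R$ that is analytic for $\Im(\hat z)>\hat v$ and equals $\hat z-\hat u+\hat v^2/(2\hat z)+O(\hat z^{-2})$ at infinity. Since $v^2\dd x=v_nN_n\hat v^2\dd\hat x$, this is \eqref{keyx}. \qed

\section{Asymptotic behavior of $q(x,t)$ as $t\to+\infty$: the case $\mu'(s)<+\infty$}
\label{s:ac}
Now $N_n\to N:=\frac12\mu'(s)$ and $\dd\nu=2\dd\sigma$. Thus $P_\nu=\pi$, and the limiting hodograph map is $(\hat x,\hat t)=(-2\hat u\hat v^{-2},\hat v^{-2})$. The limiting trajectory is $\hat x=\hat u=0$, and $v(x,t_n)/v_n\to1$ uniformly for bounded $\hat x$.

By Lemma~\ref{l:scale}, the vectors $\be_\pm$ and the matrices $\F$ form normal families in $\hat z$. The limits of $\be_\pm$ are analytic and have norm one, so they are constant. Moreover $|a|\to\ee^{-\pi N}$. By \eqref{three} and \eqref{scaled}, every limit of $\F$ satisfies the hypotheses of the following lemma, with $\vartheta(z)=N(\hat tz^2+\hat xz)$.

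\subsection{The limiting problem}
\begin{lemma}
Let $\F(z)$ be entire, with values in $\mathrm{SU}(2)$ for real $z$. Let $\be_\pm$ be unit vectors with $|\det[\be_-,\be_+]|=\ee^{-\pi N}$, and let $\vartheta(z)=\alpha z^2+\beta z$ with $\alpha>0$ and $\beta\in\R$. If $|\F\be_\mp|\le\ee^{\pm\Im(\vartheta)}$ in $\C_+$, then
\begin{equation*}
\F_z=(\vartheta'(z)\mathbf B+\mathbf C)\F,
\end{equation*}
where $\mathbf B,\mathbf C\in\mathfrak{su}(2)$ are constant, $\|\mathbf B\|=1$, $\operatorname{tr}(\mathbf{BC})=0$, and $\|\mathbf C\|=2\sqrt{\alpha N}$.
\label{l:PC}
\end{lemma}
\begin{proof}
After a real translation of $z$ we may take $\beta=0$. The matrix $\mathbf M:=\F[\be_-,\be_+]\ee^{\ii\vartheta\sigma_3}$ is bounded in $\C_+$ and has constant nonzero determinant. Hence
\begin{equation*}
\F_z\F^{-1}=-\ii\vartheta'\mathbf M\sigma_3\mathbf M^{-1}+O(1/y),\qquad z\in\C_+.
\end{equation*}
By symmetry, the entire function $\F_z\F^{-1}$ is $O(|z|+1/|y|)$ in both half-planes. The mean value inequality for $\|\F_z\F^{-1}\|^{1/2}$ improves this to $O(1+|z|)$. So $\F_z\F^{-1}=\vartheta'\mathbf B+\mathbf C$ with $\mathbf B,\mathbf C\in\mathfrak{su}(2)$. Its determinant is $\vartheta'^2+O(1)$ as $z\to\ii\infty$, whence $\det\mathbf B=1$ and $\operatorname{tr}(\mathbf{BC})=0$.

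Multiplying $\F$ on the left by a constant element of $\mathrm{SU}(2)$, we arrange that $\mathbf B=-\ii\sigma_3$ and that $\mathbf C$ is off-diagonal. This is the parabolic cylinder system. With $\gamma:=\|\mathbf C\|^2/(4\alpha)$, it has solutions with the asymptotics \cite[\S12.9]{DLMF}
\begin{align*}
\mathbf y_-&=z^{-\ii\gamma}\ee^{-\ii\vartheta}\left((1,0)^\top+o(1)\right),&&0<\arg z<\tfrac32\pi,\\
\mathbf y_+&=z^{\ii\gamma}\ee^{\ii\vartheta}\left((0,1)^\top+o(1)\right),&&-\tfrac12\pi<\arg z<\pi.
\end{align*}
The solutions $\F\be_-$ and $\F\be_+$ decay on the rays $\arg z=\frac34\pi$ and $\arg z=\frac14\pi$ respectively, so $\F\be_\pm=c_\pm\mathbf y_\pm$. Unitarity on the rays $\arg z=\pi$ and $\arg z=0$ gives $|c_-|=\ee^{-\pi\gamma}$ and $|c_+|=1$. As $\det[\mathbf y_-,\mathbf y_+]=1$, we conclude that $\gamma=N$.
\end{proof}

\begin{lemma}
Let $q_n(\xi):=v_n^{-1}\ee^{2\ii u_n\xi/v_n}q(x_n+\xi/v_n,t_n)$. Every weak $L^1$ limit of a subsequence of $q_n$ on a bounded interval has the form $c\,\ee^{\ii\xi^2/(2N)}$ with $|c|=1$.
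\label{l:chirp}
\end{lemma}
\begin{proof}
The matrices $\ee^{\ii u_n\xi\sigma_3/v_n}\F(x_n+\xi/v_n,t_n;z)$ solve the first equation in \eqref{lax} in the variable $\xi$, with potential $q_n$ and spectral parameter $\hat z$. A weakly convergent sequence in $L^1$ is uniformly integrable, so these matrices are equicontinuous in $\xi$. A subsequence therefore converges to a solution for the limiting potential $q_\infty$. Lemma~\ref{l:PC} applies to the limit for each $\xi$, with $\vartheta=N\hat z^2+\xi\hat z$. Let $\mathbf q$ be the off-diagonal matrix with upper entry $q_\infty$ and lower entry $-q_\infty^*$. Compatibility of the equations in $\xi$ and $\hat z$ reads
\begin{equation*}
\partial_\xi\left((2N\hat z+\xi)\mathbf B+\mathbf C\right)=-\ii\sigma_3+\left[-\ii\hat z\sigma_3+\mathbf q,\ (2N\hat z+\xi)\mathbf B+\mathbf C\right].
\end{equation*}
The $\hat z^2$ terms give $\mathbf B=\mp\ii\sigma_3$, so $\mathbf C$ is off-diagonal. The $\hat z$ terms give $\mathbf C=\pm2N\mathbf q$. The diagonal part of the constant terms selects the upper sign, and the off-diagonal part gives $Nq_\infty'=\ii\xi q_\infty$. Finally, $|q_\infty|=\|\mathbf C\|/(2N)=1$.
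\end{proof}

\subsection{Proof of Proposition~\ref{p:key} for $\mu'(s)<+\infty$}
The interval $I_n$ corresponds to $0\le\xi\le\delta N_n$, and $|q|^2\dd x=v_n|q_n|^2\dd\xi$. To prove \eqref{keyx} we may assume that $q_n$ is bounded in $L^2$ on this interval. The inequality then follows from Lemma~\ref{l:chirp} and the weak lower semicontinuity of the norm.

On the trajectory, Lemma~\ref{l:PC} with $\alpha=N\hat t$ and $\beta=0$ shows that $v_n\|\F^{-1}\F_z\|\to2N\sqrt{\hat t}$ at $z=u_n$. Also $X_t+2u_n=o(v_n)$. Hence \eqref{sym} gives
\begin{equation*}
v_n\int_{t_n}^{(1+\delta)t_n}|q(X(m,t),t)|\dd t\ge2N(\sqrt{1+\delta}-1)-o(1).
\end{equation*}
Dividing by $\delta N_n$ and taking $\delta\le\epsilon$ proves \eqref{keyt}. \qed

\section{Proofs of the main results}
\label{s:global}
\subsection{The solitons}
Let $t_n\to+\infty$ and $p_n:=q(\diamond,t_n)$. After passing to a subsequence, there are at most countably many sequences $x_n^k$, with $|x_n^k-x_n^l|\to\infty$ for $k\ne l$, having two properties:
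\begin{itemize}
\item $p_n(\diamond+x_n^k)\rightharpoonup p^k\ne0$ in $L^2$;
\item along any subsequence, $p_n(\diamond+x_n')\rightharpoonup0$ whenever $|x_n'-x_n^k|\to\infty$ for all $k$.
\end{itemize}
This is the standard profile decomposition. At each step one selects a new weak limit having at least half the largest available norm. Since $\sum_k\|p^k\|^2\le\|q_0\|^2$, these norms tend to zero, and a diagonal argument completes the construction. We write $Z_n=Z_n(J,L):=\bigcup_{k\le J}[x_n^k-L,x_n^k+L]$.

\begin{lemma}
The eigenvalues of the $p^k$, taken together with multiplicity, are exactly those of $q_0$.
\label{l:profiles}
\end{lemma}
\begin{proof}
For a potential $p$, set $b(x):=\int_x^\infty\ee^{2\ii z(x'-x)}p(x')\dd x'$. For $y\ge\|p\|^2$, \eqref{riccati} gives
\begin{equation*}
\ln a(z;p)=\int_\R pr\dd x=-\int_\R bp^*\dd x-\int_\R bpr^2\dd x.
\end{equation*}
The term $\int bp^*\dd x$ is analytic in all of $\C_+$ and is bounded by $\|p\|^2/(2y)$. We may assume that it converges for $p=p_n$.

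Fix $z$ with $y\ge\|q_0\|^2$. By the second property above, $\limsup_n\sup_{\R\setminus Z_n}|b_n|$ is arbitrarily small when $J$ and $L$ are large. Meanwhile $\int|p_nr_n^2|\dd x$ is bounded. Near each $x_n^k$, the translates of $b_n$ and $r_n$ converge locally uniformly, by \eqref{weakcont}. So $\int b_np_nr_n^2\dd x$ converges to the sum of the corresponding integrals for the $p^k$. It follows that
\begin{equation*}
a(z;q_0)=\ee^{\varphi(z)}\prod_ka(z;p^k)
\end{equation*}
for large $y$, with $\varphi$ analytic in $\C_+$. The product converges locally uniformly in $\C_+$ by \eqref{abound}, so the identity holds throughout $\C_+$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}
\label{s:proofmain}
We first show that for each $\epsilon>0$ and all large $t$, there are finitely many nonoverlapping intervals $I$, called \emph{cells}, such that $\sum_I\int_Iv^2\dd x\ge|\mu|-\epsilon$ and each cell satisfies
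\begin{equation}
\max_Iv\le(1+\epsilon)\min_Iv,\qquad\int_Iv^2\dd x\le\epsilon,\qquad\int_I|q|^2\dd x\ge(1-\epsilon)\int_Iv^2\dd x.
\label{cells}
\end{equation}
No cells are needed if $\mu=0$. Otherwise choose $K$ large and then $\delta$ small, and consider $I=[x,x+\delta tv(x,t)]$ with $x=X(m,t)$ and $\lambda[m,t]$ $K$-regular. The first two conditions follow from \eqref{square} and \eqref{vmass}. By \eqref{keyx}, for each typical $m$ the third holds at all sufficiently large times at which $\lambda[m,t]$ is $K$-regular. By Lemma~\ref{l:regular} and dominated convergence, for large $t$ the left endpoints satisfying \eqref{cells} contain a compact set of $v^2\dd x$-measure at least $|\mu|-\epsilon$. We cover this set from left to right, starting each new interval at its first point not to the left of the end of the previous one. This produces the cells.

Now take any $t_n\to+\infty$, cells with $\epsilon=\epsilon_n\to0$, and a profile decomposition. For fixed $J$ and $L$, the cells meeting $Z_n$ have total $v^2\dd x$-measure at most $4J\epsilon_n+2JL\sup_xv^2$, which tends to zero. The other cells carry mass of $q$ at least $|\mu|-o(1)$. Letting $J,L\to\infty$ gives
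\begin{equation*}
\|q_0\|^2\ge|\mu|+\sum_k\|p^k\|^2.
\end{equation*}
Comparing this with \eqref{trace} and Lemma~\ref{l:profiles}, we see that each $p^k$ is a pure soliton state and that $\sum_k\|p^k\|^2=4\sum_j\Im(z_j)$.

Let $Q_n:=\sum_{k\le J}p^k(\diamond-x_n^k)$ and $\eta_J:=\sum_{k>J}\|p^k\|^2$. By weak convergence, $\|p_n-Q_n\|^2\to|\mu|+\eta_J$. Since $v$ is bounded in $L^2$ and tends to zero uniformly, $\int|Q_n|v\dd x\to0$. Partition $\R$ into the cells and the complementary intervals, and let $g_n:=\mathbb E_{t_n}[|p_n-Q_n|^2]$. Using \eqref{cells} on the cells that miss $Z_n$,
\begin{equation*}
\int_\R(v^2-g_n)_+\dd x\le\int_{\R\setminus Z_n}\left||p_n|^2-|p_n-Q_n|^2\right|\dd x+o(1).
\end{equation*}
The integral on the right is uniformly small for large $L$, so the left-hand side tends to zero. Since $\int g_n\dd x\le|\mu|+\eta_J+o(1)$, it follows that $\limsup_n\int|g_n-v^2|\dd x\le\eta_J$.

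Let $J$ grow sufficiently slowly with $n$. We have shown that every sequence of times tending to infinity has a subsequence along which $Q$ and the partitions can be chosen to satisfy \eqref{Qprops}, \eqref{weak}, and
\begin{equation}
\|q-Q\|^2\to|\mu|,\qquad\int_\R|Q|v\dd x\to0.
\label{extra}
\end{equation}
The infimum of the sum of all these errors over the possible choices at time $t$ therefore tends to zero. Choosing near-minimizers proves (i), together with \eqref{Qprops} and \eqref{extra} as $t\to+\infty$.

For (ii), let $f(m,t)$ be the value of $|q|/v$ at $(X(m,t),t)$. Then $\int|q|v\dd x=\int f\dd m$, and \eqref{extra} gives
\begin{equation}
\big\||q-Q|-v\big\|^2=2|\mu|-2\int_0^{|\mu|}f(m,t)\dd m+o(1).
\label{polar}
\end{equation}
By \eqref{keyt}, \eqref{square}, Lemma~\ref{l:regular}, and Fatou's lemma,
\begin{equation*}
\liminf_{T\to+\infty}\frac1{\delta T}\int_T^{(1+\delta)T}\!\!\int_0^{|\mu|}f\dd m\dd t\ge\left(1-C\epsilon-\frac CK\right)|\mu|.
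\end{equation*}
Splitting $(0,T)$ into intervals with endpoints $(1+\delta)^{-j}T$ gives the same bound for the average over $(0,T)$. As $\epsilon$ and $K$ are arbitrary, the average over $(0,T)$ of the nonnegative quantity \eqref{polar} tends to zero. So this quantity tends to zero along a set $\mathcal T$ of density one. \qed

\subsection{Proof of Theorem~\ref{t:local}}
\label{s:prooflocal}
Lemmas~\ref{l:regular} and \ref{l:scale}(i) show that $2tv^2$, as a function of $m$ with values in $[0,+\infty]$, converges in measure to $\mu'(s(m))$. This is the last assertion of the theorem.

By \eqref{strong} and \eqref{extra}, the bounded quantity $\int|f-1|\dd m$ tends to zero along $\mathcal T$. Let $\mathcal M$ denote the Hardy--Littlewood maximal operator in the variable $m$. If $g_n\to0$ in $L^1$, then $\mathcal Mg_n\to0$ almost everywhere along a subsequence. We regard $D$ as a function of $(m,t)$ and treat the two kinds of typical $m$ separately.

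\subsubsection{The case $\mu'(s(m))<+\infty$}
Let $t_n\to+\infty$ in $\mathcal T$, and pass to a subsequence on which $\mathcal M(f(\diamond,t_n)-1)\to0$ almost everywhere. Fix a typical $m$ where this holds, and consider those $n$ for which $\lambda[m,t_n]$ is $K$-regular. Since $v/v_n\to1$ for bounded $\xi$, we have $|q_n|\to1$ in $L^1(-L,L)$. So $q_n$ is weakly precompact in $L^1$, and by Lemma~\ref{l:chirp} its limits are chirps of modulus one. The unimodular functions $q_n/|q_n|$ (taken to be $1$ where $q_n=0$) then converge weakly in $L^2$ without loss of norm, and hence strongly. Thus $D(m,t_n)\to0$. Letting $K\to\infty$ and using Lemma~\ref{l:regular}, these $m$ contribute nothing to \eqref{local}.

\subsubsection{The case $\mu'(s(m))=+\infty$}
Fix $K$, $\epsilon$, and $\delta$ as in Proposition~\ref{p:key}. For any $t_n\to+\infty$, the functions
\begin{equation*}
g_n(m):=\frac1{\delta t_n}\int_{t_n}^{(1+\delta)t_n}|f(m,t)-1|\dd t
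\end{equation*}
tend to zero in $L^1$, so we may assume that $\mathcal Mg_n\to0$ almost everywhere. Fix a typical $m$ where this holds, and again consider only the $K$-regular times $t_n$.

Let $\operatorname{Av}$ denote the average with respect to $\dd m'\dd t$ over the tube of trajectories $x=X(m',t)$ with $|m'-m|\le2Lv_n$ and $t_n\le t\le(1+\delta)t_n$. The tube has width $O(L/v_n)=o(t_nv_n)$, so it lies in the square \eqref{square}. Take $z$ as in \eqref{align}. By \eqref{spin}, $\ell_1$ varies by $O(L)=o(N_n)$ across the tube. Hence \eqref{align} holds uniformly for all trajectories in the tube. For large $n$ we therefore have
\begin{equation*}
\operatorname{Av}\left[\Re(q\omega^*)/v_n\right]\le-1+C\epsilon,\qquad\operatorname{Av}\big||q|/v_n-1\big|\le C\epsilon.
\end{equation*}
Write $q=|q|\chi$ with $|\chi|=1$. Then
\begin{equation*}
\operatorname{Av}\left[|\omega+\chi|^2+\varsigma^2\right]=\operatorname{Av}\left[2+2\Re(\chi\omega^*)\right]\le C\epsilon.
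\end{equation*}
Combining these bounds with the second equation in \eqref{spin} gives
\begin{equation*}
\operatorname{Av}|q/v_n+\omega|\le C\sqrt\epsilon,\qquad\operatorname{Av}\left|\partial_x(\ee^{2\ii u_nx}\omega)\right|\le Cv_n\sqrt\epsilon.
\end{equation*}
Thus, on average over the tube, $\ee^{2\ii u_nx}q/v_n$ is within $C_L\sqrt\epsilon$ of a unimodular function of $t$ alone. Each cross-section of the tube contains the window in the definition of $D(m,t)$. Moreover $|\lambda[m,t]-\lambda_n|\le\epsilon v_n$ and $tv^2\to+\infty$. Therefore
\begin{equation*}
\limsup_{n\to\infty}\frac1{\delta t_n}\int_{t_n}^{(1+\delta)t_n}D(m,t)\dd t\le C_L\sqrt\epsilon.
\end{equation*}
Integrate in $m$, using $D\le1$ and Lemma~\ref{l:regular}, and split $(0,T)$ as before. These $m$ contribute at most $(C_L\sqrt\epsilon+C/K)|\mu|$ to the upper limit in \eqref{local}. Since $\epsilon$ and $K$ are arbitrary, the proof is complete. \qed

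\subsection{Proof of Corollary~\ref{c:rates}}
\label{s:proofrates}
Here $Q=0$. Along $\mathcal T$, we have $|q|^2-v^2\to0$ in $L^1(\R)$, and $|q|/v\to1$ in measure as a function of $m$. So it suffices to examine the size of $v=\Im(\lambda[m,t])$. By Lemma~\ref{l:regular} we need only do so at $K$-regular times. At such times the same lemma and the definition of $\MK$ give constants $C_K'$ and $C_K''$ with
\begin{equation*}
2tv^3\le\mu(B(s(m),C_K'v))\le C_K''tv^3.
\end{equation*}
Since $v\to0$, the quantity $tv^3$ stays bounded away from zero if $s(m)$ is an atom and tends to zero otherwise. Together with $2tv^2\to\mu'(s(m))$, this proves (i). Under the hypothesis of (ii) we get $tv^3=v^{d+o(1)}$, that is, $v=t^{-1/(3-d)+o(1)}$. The lower bound for all large $t$ follows from this and \eqref{weak}, because $\mathbb E_t[|q|^2]\le\|q(\diamond,t)\|_{L^\infty}^2$. \qed

\appendix
\section{Proof of Proposition~\ref{p:exist}}
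\label{a:exist}
Assume $\mu\neq0$. For each $n$ choose distinct real points $s_1,\dots,s_n$ so that $n^{-1}|\mu|\sum_j\delta_{s_j}\to\mu$ weakly. If $\mu$ has compact support, choose them in a fixed bounded set. Put $z_j:=s_j+\ii|\mu|/(4n)$. Locally uniformly in $\C_+$,
\begin{equation*}
B_n(z):=\prod_{j=1}^n\frac{z-z_j}{z-z_j^*}\to S(z):=\exp\left(-\frac\ii2\int_\R\frac{\dd\mu(s)}{z-s}\right),\qquad|S|=\ee^{-P_\mu}.
\end{equation*}
Let $p_n$ be the classical $n$-soliton potential \cite{ZS} with eigenvalues $z_j$ and norming constants fixed by $\bphi_-(0;z_j)=\bphi_+(0;z_j)$. Its matrix $[\bphi_-,\bphi_+]$ at $x=0$ is rational, is unitary on $\R$, has determinant $B_n$, and tends to $\mathbb I$ at infinity. We claim that it equals $\mathbf N(B_n)$, where
\begin{equation*}
\mathbf N(w):=\frac12\begin{bmatrix}1+w&1-w\\1-w&1+w\end{bmatrix}.
\end{equation*}
Indeed, $[\bphi_-,\bphi_+]\mathbf N(B_n)^{-1}$ has removable singularities at the $z_j$ and takes values in $\mathrm{SU}(2)$ on $\R$. By reflection and Liouville's theorem it equals $\mathbb I$.

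By \eqref{trace}, $\|p_n\|^2=|\mu|$, so a subsequence converges weakly to some $p\in L^2(\R)$. By \eqref{weakcont} and its counterpart for $\bphi_+$, the Jost functions of $p$ at $x=0$ are proportional to the columns $\mathbf n_-,\mathbf n_+$ of $\mathbf N(S)$ for large $y$. Analytic continuation gives $\bphi_\pm(0;z)=c_\pm(z)\mathbf n_\pm(z)$, with $c_\pm$ analytic and nonvanishing in $\C_+$.

The function $-\ln|\mathbf n_\pm|=-\frac12\ln(\frac12(1+|S|^2))$ is bounded, nonnegative, and superharmonic. Its nontangential boundary values vanish almost everywhere, because $\mu$ is singular. Its greatest harmonic minorant is therefore zero, so it is a Green potential. By Lemma~\ref{l:green}, the harmonic function $\ln|c_\pm|$ is a difference of two Green potentials, and hence it vanishes. Thus $|a(z;p)|=|\det\mathbf N(S)|=\ee^{-P_\mu}$, as required.

Finally, the polynomial conserved quantities of $p_n$ are constant multiples of $\sum_j\Im(z_j^{l+1})$ for $l\ge0$; see \cite{KT20}. For compactly supported $\mu$, each of them is bounded in $n$. These quantities control the Sobolev norms by the Gagliardo--Nirenberg inequality, so $p\in H^k(\R)$ for every $k$. \qed

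\end{document}
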